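\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmO}{\mathrm{O}}
\newcommand{\klin}{k_{\mathrm{lin}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Wavenumber selection by spinodal decomposition fronts\\ in the Cahn--Hilliard equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that the invasion of a spinodally unstable mixture selects the speed and the wavenumber predicted by linear marginal stability. The setting is the one-dimensional Cahn--Hilliard equation at critical composition, for an explicit class of even double-well potentials. The class contains the mean-field potential at low temperature, but not the quartic. We prove that there is exactly one critical invasion front and that it leaves behind a periodic pattern with the predicted wavenumber. This front attracts an open and dense set of steep initial data of arbitrary size, with logarithmic shifts in position and phase. There is no small parameter and no spectral hypothesis. The main tool is a multiplier, in the sense of absolute stability theory, built from a fractional power of the half-period time shift.
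\end{abstract}

\noindent{\small\textbf{Keywords:} Cahn--Hilliard equation, spinodal decomposition, pulled fronts, wavenumber selection, marginal stability, Zames--Falb multipliers}

\section{Introduction and main results}

This paper concerns the Cahn--Hilliard equation
\begin{equation}\label{e:ch}
u_t=-\big(u_{xx}+u-f(u)\big)_{xx},\qquad x\in\R,
\end{equation}
where $f(u)-u=W'(u)$ is the derivative of a double-well potential. A localized disturbance of the unstable mixture $u\equiv0$ grows and spreads. Behind its leading edge a regular periodic pattern appears, which is itself unstable and later coarsens. The marginal stability conjecture \cite{DL,vS} asserts that the linearization at $u=0$ determines both the speed of spreading and the wavelength of this pattern.

For $f(u)=u^3$, Scheel \cite{S} used Conley index theory to construct modulated fronts with the predicted speed, frequency and spatial decay. That construction says nothing about uniqueness or stability. The main question left open in \cite[\S7]{S} is selection: do compactly supported disturbances actually produce the predicted speed and wavelength?

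For the Fisher--KPP equation, selection with a logarithmic delay goes back to Bramson \cite{Br}. Without comparison principles, it has been proved for pulled fronts that are stationary in a comoving frame, for data near the front and under spectral hypotheses \cite{AS,Av}. For pattern-forming fronts in the Swift--Hohenberg equation, there are upper bounds on the speed \cite{CE} and stability results for faster fronts \cite{ES}. Selection of pushed pattern-forming fronts has been shown in the FitzHugh--Nagumo system \cite{ACR}. We refer to \cite{AHS} for a recent review. We know of no proof in the literature that a pulled front selects a wavenumber in a Cahn--Hilliard equation.

We give such a proof here for a class of potentials. There are three obstacles. The front is not explicit, and it is not close to a solution of an amplitude equation. Its wake is unstable, so perturbations do not stay small. Finally, because of the conservation law, monotonicity of $f$ does not by itself give a contraction in the critically weighted $L^2$-norm.

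Our way around these obstacles is to use almost nothing about the front except that it changes sign after half a period. Monotonicity of $f$ then yields one integral inequality for each shift by a multiple of the half period. A suitable combination of these inequalities controls the difference between the front and \emph{any} solution, however large. Multipliers made of time shifts are due to O'Shea \cite{OS} and Zames and Falb \cite{ZF}. Shifts by multiples of the period have been used for periodic control systems by Altshuller \cite{Al}. What is specific to the front problem is that the multiplier must have a phase jump at the invasion frequency, and a fractional power provides this jump.

\subsection{Potentials and linear predictions}Throughout, $f$ is smooth and odd, all its derivatives are bounded, and
\begin{itemize}
\item[(H1)] $f'(0)=0$ and $0\le f'\le K:=3/2$;
\item[(H2)] $f(u)/u$ is strictly increasing for $u>0$, and $f(u)-f_\infty u$ is bounded for some $f_\infty>1$.
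\end{itemize}
Thus $W$ is an even double well with $-1=W''(0)\le W''\le 1/2$. The main example is the mean-field potential
\[
W(u)=\frac1{1-\Theta}\Big(\frac\Theta2u^2-\log\cosh u\Big),\qquad 0<\Theta\le\frac13,
\]
where $\Theta$ is the temperature in units of the critical temperature. Another example is $f(u)=u^3$ for $|u|\le0.7$, continued for larger $u$ as a convex and eventually affine function of slope at most $3/2$. The untruncated cubic violates (H1), and our results do not apply to it; see Section~\ref{s:6}.

In a frame of speed $s$, the linearization at $u=0$ has the dispersion relation $\lambda=-\nu^4-\nu^2+s\nu$. At the linear spreading speed, it has the double root $\lambda=\rmi\omega$, $\nu=-\eta+\rmi k_*$, where \cite{vS,S}
\begin{equation}\label{e:const}
\eta^2=\frac{\sqrt7-1}{24},\quad k_*^2=\frac{\sqrt7+3}{8},\quad
s=12\eta k_*^2-2\eta-4\eta^3,\quad \omega=8\eta k_*^3 .
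\end{equation}
From now on $s$ and $\omega$ have these values. Numerically, $\eta=0.26186$, $k_*=0.84007$, $s=1.62208$ and $\omega=1.24198$. The predicted wavenumber in the wake is
\[
\klin=\omega/s=0.7657\ldots
\]
It differs both from $k_*$ and from the fastest growing wavenumber $1/\sqrt2$.

\subsection{Existence, uniqueness and selection of critical fronts}

A \emph{critical front} is a bounded solution $u=U(x-st,\omega t)\not\equiv0$ of \eqref{e:ch} such that $U(\xi,\vartheta)$ is $2\pi$-periodic in $\vartheta$ and $U=\rmO(\xi\rme^{-\eta\xi})$ as $\xi\to\infty$.

\begin{Theorem}[the critical front]\label{t:1}
Assume (H1) and (H2). There is a critical front $U_*$, and it is unique up to translations in $\xi$ and $\vartheta$. It satisfies $U_*(\xi,\vartheta+\pi)=-U_*(\xi,\vartheta)$. There is a steady state $u_{\mathrm p}(\klin x)$ of \eqref{e:ch}, with minimal period $2\pi/\klin$, such that
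\[
\min_{\varphi}\ \sup_{|\xi-\xi_1|\le1,\ \vartheta\in\R}\big|U_*(\xi,\vartheta)-u_{\mathrm p}(\klin\xi+\vartheta+\varphi)\big|\to0\qquad\text{as }\xi_1\to-\infty .
\]
\end{Theorem}

Let $\mathcal X$ be the Banach space of continuous functions with finite norm
\[
\|u_0\|_{\mathcal X}=\sup_{x\in\R}|u_0(x)|+\sup_{x\ge0}\,(1+x)^{9/4}\rme^{\eta x}|u_0(x)| .
\]
It contains all compactly supported and all step-like continuous data. Since $f$ is Lipschitz, each $u_0\in\mathcal X$ gives a unique global mild solution, which is smooth for $t>0$.

\begin{Theorem}[selection]\label{t:2}
Assume (H1) and (H2). There is a continuous function $\mathcal A:\mathcal X\to\C$ with the following properties.
\begin{itemize}
\item[(i)] The open set $\{\mathcal A\ne0\}$ is dense in $\mathcal X$. Its intersection with $C_c^\infty(\R)$ is dense in $C_c^\infty(\R)$ for the same norm.
\item[(ii)] If $\mathcal A(u_0)\neq0$, there are constants $x_\infty$, $\vartheta_\infty$ and $C$ such that, with
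\[
\sigma(t)=st-\frac{3}{2\eta}\log t+x_\infty,\qquad
\vartheta(t)=\omega t-\frac{3k_*}{2\eta}\log t+\vartheta_\infty,
\]
we have, for all $x\in\R$ and $t\ge2$,
\begin{equation}\label{e:main}
\big|u(x,t)-U_*(x-\sigma(t),\vartheta(t))\big|\le Ct^{-1/10}\big(1+\rme^{-\eta(x-\sigma(t))}\big).
\end{equation}
\item[(iii)] If $\mathcal A(u_0)=0$, then \eqref{e:main} holds with $U_*$ replaced by $0$ and $x_\infty=0$.
\end{itemize}
\end{Theorem}

In case (ii), the solution converges to the front uniformly on $x\ge\sigma(t)-\frac1{20\eta}\log t$. Together with Theorem~\ref{t:1}, this is the selection of the wavenumber: as the front passes a distant point, it lays down the pattern $u_{\mathrm p}$ around that point, with an error that tends to zero. The initial disturbance enters only through $x_\infty$ and $\vartheta_\infty$. The logarithmic corrections agree with the formal predictions of \cite{SSES}. For localized data, the same statements hold for the left-moving front, by reflection.

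\medskip\noindent
\emph{Outline:} Section~\ref{s:2} introduces the multiplier and derives a priori bounds. Theorem~\ref{t:1} is proved in Section~\ref{s:3}. In Section~\ref{s:4} we show that, near the interface, a single complex amplitude controls the distance between a solution and a front. Section~\ref{s:5} computes this amplitude from the leading edge and proves Theorem~\ref{t:2}. We discuss limitations in Section~\ref{s:6}. The Appendix verifies the elementary inequality in which the value $K=3/2$ is used.

\section{A multiplier and a priori estimates}\label{s:2}

\subsection{Weighted variables}

We work in the variables $\xi=x-st$ and $t$, and put
\[
v=\rme^{\eta\xi}u,\qquad F=\rme^{\eta\xi}f(u).
\]
For the Fourier transform $\hat v(k)=\int\rme^{-\rmi k\xi}v\,\rmd\xi$, equation \eqref{e:ch} becomes
\begin{equation}\label{e:v}
\partial_t\hat v=\lambda_0(k)\hat v-z(k)\hat F,\qquad z=(k+\rmi\eta)^2,\qquad \lambda_0=-R+\rmi\Omega,
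\end{equation}
where, by \eqref{e:const},
\[
R=(k^2-k_*^2)^2,\qquad \Omega=4\eta k(3k_*^2-k^2),\qquad \omega-\Omega=4\eta(k-k_*)^2(k+2k_*).
\]
For real $k$, the curve $\lambda_0$ meets the imaginary axis only at $\lambda_0(\pm k_*)=\pm\rmi\omega$. Near $k_*$,
\[
\lambda_0(k)=\rmi\omega-D(k-k_*)^2+\rmO(|k-k_*|^3),\qquad D=4k_*(k_*+3\rmi\eta),\qquad 0<\arg D<\pi/4 .
\]
The transfer function from $-F$ to $v$ is
\[
G(\lambda,k)=\frac{z(k)}{\lambda-\lambda_0(k)} .
\]
We write $G(\lambda)$ for the corresponding Fourier multiplier in $\xi$.

The difference $w$ of two weighted solutions satisfies \eqref{e:v} with $F$ replaced by a function $g$ with $|g|\le K|w|$. Duhamel's formula and Gronwall's inequality therefore give the smoothing estimate
\begin{equation}\label{e:smooth}
|w(\xi,t)|\le C\big\|\rme^{-|\,\cdot\,-\xi|}w(\cdot,t')\big\|_{L^2},\qquad \tfrac12\le t-t'\le1 .
\end{equation}

\subsection{The multiplier}

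Let $\beta=\frac2\pi\arctan0.7\in(0,1)$. In the expansion $(1-y)^\beta=1-\sum_{n\ge1}h_ny^n$, the coefficients $h_n$ are positive and sum to one. For $\Re\lambda\ge0$ define
\[
Z(\lambda)=\big(1+\rme^{-\pi\lambda/\omega}\big)^\beta .
\]
Then $c\min(\Re\lambda,1)^\beta\le|Z|\le2$ and $|\arg Z|\le\arctan0.7$. For $\delta\ge0$, the symbol $Z(\lambda+\delta)$ belongs to the causal operator
\[
(Z_\delta y)(t)=\sum_{n\ge1}h_n\Big(y(t)-(-1)^n\rme^{-n\pi\delta/\omega}\,y(t-n\pi/\omega)\Big).
\]
We call $U(\xi,t)$ \emph{antiperiodic} if $U(\xi,t+\pi/\omega)=-U(\xi,t)$. The first lemma is the nonlinear half of the argument.

\begin{Lemma}\label{l:zf}
Let $U$ be antiperiodic, let $u$ be any function, and put $w=\rme^{\eta\xi}(u-U)$ and $g=\rme^{\eta\xi}(f(u)-f(U))$. Let $\varrho(t)\ge0$ be a weight such that $\rme^{-\delta t}\varrho^2$ is nonincreasing. Then, for each $\xi$ with $\varrho\, w(\xi,\cdot)\in L^2(\R)$,
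\[
\int_\R\varrho^2\,g\,Z_\delta\big(w-g/K\big)\,\rmd t\ge0 .
\]
\end{Lemma}

\begin{proof}
Fix $\xi$ and write $g(t)=N_t(w(t))$. The function $N_t$ is nondecreasing and $K$-Lipschitz, and $N_t(0)=0$. Since $f$ is odd and $U$ is antiperiodic, $N_{t-\pi/\omega}(w)=-N_t(-w)$. The primitive $\Psi_t(w)=\int_0^wN_t$ is convex with $K$-Lipschitz derivative, so
\[
\Psi_t(w')\ge\Psi_t(w)+N_t(w)(w'-w)+\tfrac1{2K}\big(N_t(w')-N_t(w)\big)^2 .
\]
Put $\Phi_t=\Psi_t-N_t^2/(2K)$. Taking $w=0$ shows that $\Phi_t\ge0$. With $y=w-N_t(w)/K$ and $y'=w'-N_t(w')/K$, the inequality reads
\[
N_t(w)(y-y')\ge\Phi_t(w)-\Phi_t(w').
\]
We use it with $w'=0$ and with $w'=(-1)^nw(t-n\pi/\omega)$. Write $\Phi(t)=\Phi_t(w(t))$ and $a_n=\rme^{-n\pi\delta/\omega}\le1$. A convex combination of the two inequalities gives
\[
g(t)\big(y(t)-(-1)^na_n\,y(t-n\pi/\omega)\big)\ge\Phi(t)-a_n\Phi(t-n\pi/\omega).
\]
After multiplication by $\varrho^2$ and integration, the right-hand side becomes
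\[
\int\big(\varrho^2(t)-a_n\varrho^2(t+n\pi/\omega)\big)\Phi(t)\,\rmd t\ge0.
\]
Summing with the weights $h_n$ proves the lemma.
\end{proof}

The linear half is a frequency inequality with the opposite effect. It is proved in the Appendix.

\begin{Lemma}\label{l:freq}
There is $c>0$ such that, for all $k\in\R$ and $\Re\lambda>0$,
\[
\Re\Big[Z(\lambda)\big(G(\lambda,k)+1/K\big)\Big]\ge c\,|Z(\lambda)|\,\big(1+|G(\lambda,k)|\big).
\]
\end{Lemma}

For $n\in\Z$ and $\delta>0$, the number $Z(\delta+\rmi n\omega)$ is real and positive. Hence
\begin{equation}\label{e:circle}
\Re G(\delta+\rmi n\omega,k)+1/K\ge c .
\end{equation}

\subsection{A priori bounds}

We extend $u$, $v$ and $F$ by zero to $t<0$.

\begin{Lemma}\label{l:ap}
Uniformly for $u_0$ in bounded subsets of $\mathcal X$,
\[
\|u(t)\|_{L^\infty}\le C\log(2+t),\qquad \|v(t)\|_{L^2\cap L^\infty}\le C(1+t)^C,\qquad |F(\xi,t)|\le C(1+t)^C\rme^{-\eta|\xi|}.
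\]
\end{Lemma}

\begin{proof}
In the steady frame,
\[
u_t=-u_{xxxx}+(f_\infty-1)u_{xx}+(f(u)-f_\infty u)_{xx}.
\]
The kernel with symbol $\rme^{-t(k^4+(f_\infty-1)k^2)}$ is bounded in $L^1$, and its second derivative has $L^1$-norm at most $C\min(t^{-1/2},t^{-1})$. Duhamel's formula and (H2) give the first bound.

For $T\ge1$, apply Lemma~\ref{l:zf} with $U=0$, $\delta=0$ and $\varrho=\rme^{-t/T}1_{t\le T}$. By causality, we may replace $F$ by $F_T=F1_{t\le T}$ in \eqref{e:v}. The solution $v_{\mathrm{lin}}$ of the homogeneous equation satisfies $\|v_{\mathrm{lin}}(t)\|_{L^2}\le\|v(0)\|_{L^2}$. Plancherel's theorem on the line $\Re\lambda=1/T$ and Lemma~\ref{l:freq} give, with norms in $L^2(\R^2)$,
\[
cT^{-\beta}\|\rme^{-t/T}F_T\|^2\le2\,\|\rme^{-t/T}F_T\|\,\|\rme^{-t/T}v_{\mathrm{lin}}\| .
\]
Since $|G|\le CT$ on this line, both $F$ and $v$ are bounded by $CT^3$ in $L^2(\R\times(0,T))$. The second bound follows from \eqref{e:smooth}. For the third, use $|f(u)|\le K|u|$ when $\xi\le0$, and $|f(u)|\le C|u|^3$ when $\xi\ge0$.
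\end{proof}

\section{The critical front}\label{s:3}

\subsection{The resolvent near the double root}\label{s:3.1}

For small $p$ with $|\arg p|\le2\pi/3$, the equation $\lambda_0(k)=\rmi\omega+p$ has a root that is analytic in $\sqrt p$ and satisfies
\begin{equation}\label{e:kplus}
k_+(p)=k_*-\rmi\sqrt{p/D}+\rmO(p),\qquad \Im k_+(p)\le-c|p|^{1/2}.
\end{equation}
The second root near $k_*$ lies in the upper half plane, and the remaining two roots stay away from the real axis.

For large $Y$ and $|\lambda\mp\rmi\omega|\le cY^{-2}$, the function $G(\lambda,\cdot)$ is bounded by $CY^2$ on the line $\Im k=-1/Y$. It therefore defines an operator $\tilde G(\lambda)$ on $\rme^{\xi/Y}L^2(\R)$. This operator is analytic in $\lambda$ and has norm at most $CY^2$. For $\lambda=\rmi\omega+p$ with $\Re p>0$, the residue theorem shows that
\begin{equation}\label{e:res}
G(\lambda)-\tilde G(\lambda)\quad\text{has the kernel}\quad \kappa(p)\,\rme^{\rmi k_+(p)(\xi-\xi')},\qquad |\kappa(p)|\le C|p|^{-1/2}.
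\end{equation}
The situation near $-\rmi\omega$ follows by complex conjugation.

\subsection{Uniqueness}

In the proofs we regard fronts as functions of $(\xi,t)$. For a critical front $U$, the function $V=\rme^{\eta\xi}U$ grows at most linearly, and $F_U=\rme^{\eta\xi}f(U)$ is $\rmO(\rme^{-\eta|\xi|})$. Let $V_n$ and $F_n$ be their coefficients with respect to $\rme^{\rmi n\omega t}$. By \eqref{e:v},
\begin{equation}\label{e:harm}
V_n=-G(\rmi n\omega)F_n\quad(n\ne\pm1),\qquad V_{\pm1}=-\tilde G(\pm\rmi\omega)F_{\pm1}.
\end{equation}
We define the \emph{amplitude} of $U$ by
\[
\alpha(U)=\hat F_1(k_*),\qquad \alpha(0)=0.
\]
Replacing $U(\xi,\vartheta)$ by $U(\xi-\xi_0,\vartheta+\vartheta_0)$ multiplies $\alpha$ by
\begin{equation}\label{e:shift}
\rme^{(\eta-\rmi k_*)\xi_0+\rmi\vartheta_0}.
\end{equation}

\begin{Lemma}\label{l:uniq}
Let each of $U$ and $U'$ be a critical front or zero. If $\alpha(U)=\alpha(U')$, then $U=U'$.
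\end{Lemma}

\begin{proof}
Let $w=V-V'$ and $g=F_U-F_{U'}$. Since $\hat g_1(k_*)=0$, formula \eqref{e:res} gives
\[
\big\langle g_1,(G-\tilde G)(\rmi\omega+\delta)g_1\big\rangle=\rmO(\delta^{1/2}).
\]
By \eqref{e:harm}, it follows that $\langle g_n,w_n\rangle=-\lim_{\delta\searrow0}\langle g_n,G(\delta+\rmi n\omega)g_n\rangle$ for every $n$. On the other hand, $g(w-g/K)\ge0$ pointwise, by (H1). Integrating over $\R$ and one period, and using \eqref{e:circle}, we obtain $0\le-c\|g\|_{L^2}^2$. Hence $g=0$, and $w=0$ by \eqref{e:harm}.
\end{proof}

In particular, critical fronts have nonzero amplitude. The factor \eqref{e:shift} takes every nonzero complex value, so any two critical fronts are translates of each other.

\subsection{Existence}

For a constant $q$, let $d_q(\lambda,\nu)=\lambda+\nu^4+(1-q)\nu^2-s\nu$. We need the location of its roots for $\lambda=\rmi n\omega$ with $n$ odd.

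For $q=0$, we use \cite[Lemma~5.1]{S}: every root with $\Re\nu<0$ satisfies $\Re\nu\le-\eta$, and equality holds only at the double roots, for $n=\pm1$. A purely imaginary root would require $n\klin\in\{0,\pm1\}$, so there is none.

For $q=f_\infty\in(1,3/2]$, there is no root with $-\eta\le\Re\nu\le0$. Indeed, if $\Re\nu=-\gamma\in[-\eta,0)$, then $\Re d_q\ge s\gamma-8\gamma^4-\gamma^2/2>0$. If $\nu$ is imaginary, then $\Re d_q$ vanishes only at $\nu=0$, where $d_q=\rmi n\omega$.

Consequently, there is $\gamma_0>0$ such that, for $q\in\{0,f_\infty\}$ and small $\delta\ge0$, the symbol $\nu^2/d_q(\delta+\rmi n\omega,\nu)$ has no pole in $-\frac34\eta\le\Re\nu\le\gamma_0$. It is integrable on vertical lines in this strip, uniformly in $n$. It thus defines a convolution kernel $\mathcal G_q(\xi)$, acting on antiperiodic $L^2$-functions of $t$, with
\begin{equation}\label{e:green}
\|\mathcal G_q(\xi)\|\le C\min\big(\rme^{-3\eta\xi/4},\rme^{\gamma_0\xi}\big).
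\end{equation}
For $q=\delta=0$, a further shift of the contour gives $\|\mathcal G_0(\xi)\|\le C(1+\xi)\rme^{-\eta\xi}$ for $\xi\ge0$.

\begin{Lemma}\label{l:ex}
There is an antiperiodic critical front.
\end{Lemma}

\begin{proof}
\emph{A damped and forced problem.} Choose a real $\psi\in C_c^\infty$ with $\hat\psi(k_*)\neq0$. For small $\delta>0$, we look for an antiperiodic solution of
\begin{equation}\label{e:damped}
U_t+\delta U=sU_\xi-\big(U_{\xi\xi}+U-f(U)-\delta\,\rme^{-\eta\xi}\psi\cos\omega t\big)_{\xi\xi}
\end{equation}
such that $V=\rme^{\eta\xi}U$ is square integrable over $\R$ and one period. Let $G_\delta$ have the symbol $G(\delta+\rmi n\omega,k)$. Write $F_U=\frac K2V+N(V)$, where $N$ is odd and $\frac K2$-Lipschitz. The equation becomes
\[
V=-\big(1+\tfrac K2G_\delta\big)^{-1}G_\delta\big(N(V)+\delta\psi\cos\omega t\big).
\]
By \eqref{e:circle} and the boundedness of $G_\delta$, the symbol of $\frac K2G_\delta(1+\frac K2G_\delta)^{-1}$ has modulus uniformly less than one. The contraction mapping principle gives a solution. By parabolic regularity, $V$ is bounded, so $U\to0$ as $\xi\to\infty$.

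\emph{Uniform bounds.} The function $h=f(U)-f_\infty U+\delta\rme^{-\eta\xi}\psi\cos\omega t$ is bounded, uniformly in $\delta$. Each harmonic of $U-\mathcal G_{f_\infty}*h$ solves a homogeneous equation with constant coefficients and is $\rmO(1+\rme^{-\eta\xi})$. It vanishes, because there are no roots with $-\eta\le\Re\nu\le0$. By \eqref{e:green} and parabolic regularity, $U$ and all its derivatives are bounded uniformly in $\delta$.

\emph{Nontriviality.} Let $c_0>0$ be small and independent of $\delta$, and suppose that $|U|\le c_0$ everywhere. We have
\[
U=\mathcal G_0*\big(f(U)+\delta\rme^{-\eta\xi}\psi\cos\omega t\big),\qquad |f(U)|\le Cc_0^2|U|.
\]
A Neumann series based on \eqref{e:green}, followed by parabolic regularity, gives $|U|\le C\delta\min(\rme^{-2\eta\xi/3},1)$. Hence $|F_U|\le C\delta^3\rme^{-\eta|\xi|}$. Now $\hat V_1$ is analytic in $-\eta<\Im k<0$, and
\[
(\delta+\rmi\omega-\lambda_0)\hat V_1=-z\big(\hat F_1+\tfrac\delta2\hat\psi\big).
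\]
At $k=k_+(\delta)$ this forces $\hat\psi(k_+(\delta))=\rmO(\delta^2)$, which is false for small $\delta$.

\emph{Passage to the limit.} There is therefore a largest $\xi$ with $\max_t|U(\xi,t)|=c_0$. We translate this point to the origin and let $\delta\to0$ along a subsequence. The limit $U_*$ is a bounded, nonzero, antiperiodic solution, with $|U_*|\le c_0$ for $\xi\ge0$. In $U_*=\mathcal G_0*f(U_*)$, we treat the contribution from $\xi<0$ as a forcing term. The same Neumann series gives $U_*=\rmO(\rme^{-2\eta\xi/3})$ as $\xi\to\infty$. Then $f(U_*)=\rmO(\rme^{-2\eta\xi})$, and the sharp bound on $\mathcal G_0$ gives $U_*=\rmO(\xi\rme^{-\eta\xi})$.
\end{proof}

\subsection{The wake}

\begin{proof}[Proof of Theorem~\ref{t:1}]
It remains to identify the wake. We use a spatial Lyapunov function, as in \cite[\S2.2]{S}. In the steady frame, let $u=U_*(x-st,\omega t)$, $\mu=W'(u)-u_{xx}$ and $e=\frac12u_x^2+W(u)$. Then
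\[
e_t=(u_xu_t+\mu\mu_x)_x-\mu_x^2.
\]
Denote by $\langle\cdot\rangle$ the average over one period at fixed $\xi$. The bounded function
\[
J(\xi)=\langle se+u_xu_t+\mu\mu_x\rangle
\]
satisfies $J'=\langle\mu_x^2\rangle$ and $J(+\infty)=sW(0)$. Moreover $J(-\infty)<J(+\infty)$. Otherwise $u$ would be a steady state, hence periodic in $x$, and hence zero.

Every limit of translates $U_*(\cdot+\xi_j,\cdot)$ with $\xi_j\to-\infty$ therefore has $\mu_x=0$ and is not zero. It is a steady state $u_\infty(x)$. Antiperiodicity gives $u_\infty(x+\pi/\klin)=-u_\infty(x)$, and so $\mu=0$. Thus
\[
u_\infty''+\big(1-f(u_\infty)/u_\infty\big)u_\infty=0 .
\]
The zeros of $u_\infty$ are equally spaced, and their spacing divides $\pi/\klin<2\pi$. By Sturm's comparison theorem the spacing is at least $\pi$, so it equals $\pi/\klin$. Since $f(u)/u$ is strictly increasing, the positive solution of the Dirichlet problem on an interval of this length is unique \cite{BO}. All limits are therefore translates of one pattern $u_{\mathrm p}$.
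\end{proof}

\section{Rigidity near the interface}\label{s:4}

In this section and the next, $u$ is the solution with initial value $u_0\in\mathcal X$. We study it near a large time $T$. Fix $0<\varepsilon\le1/200$ and put
\[
Y=\log^2T,\qquad \delta=T^{-\varepsilon},\qquad \tau=\delta^{-5}.
\]
A quantity is \emph{negligible} if it is $\rmO(T^{-N})$ for every $N$. Constants may depend on $\varepsilon$ and on a bound for $\|u_0\|_{\mathcal X}$. We write $\|\cdot\|$ for the norm in $L^2(-Y,Y)$.

We compare $u$ with a \emph{reference solution} $U$. This is either zero or a translate of $U_*$ whose amplitude $\alpha$ satisfies $T^{-2}\le|\alpha|\le1$. Put
\[
w=\rme^{\eta\xi}(u-U),\qquad g=F-F_U .
\]
By Lemma~\ref{l:ap}, $w$ and $g$ grow at most polynomially, and the part of $g$ in $|\xi|>Y$ is negligible, up to a polynomial factor in $t$. We will use these two facts to discard tails without further comment.

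Write $\check g=\rme^{-\rmi k_*\xi-\rmi\omega t}g$, and define the local amplitude
\[
(\Pi g)(t)=\int_\R\int_{-Y}^Y\frac{\delta}{2\sqrt\pi}\,\rme^{-\delta^2(t-t')^2/4}\,\check g(\xi,t')\,\rmd\xi\,\rmd t' .
\]
Note that $\Pi F_U=\alpha$, up to a negligible error. Finally, let
\[
\varrho_t(t')=\rme^{-|t'-t|/\tau},\qquad m(t)=\Big(\int\varrho_t(t')^2\,\|g(t')\|^2\,\rmd t'\Big)^{1/2}.
\]

\begin{Proposition}\label{p:rig}
For $|t-T|\le T/4$, up to negligible errors,
\[
m(t)\le C\delta^{-1/4}\|\varrho_t\,\Pi g\|_{L^2(\R)},\qquad
\Big(\int_{t-1}^t\|w(t')\|^2\,\rmd t'\Big)^{1/2}\le C\delta^{-2}m(t).
\]
\end{Proposition}

\begin{proof}
\emph{Step 1: a representation that is local in time.} Let $M$ be a large constant. Let $\chi(\varpi)$ be an even cutoff, smooth on the scale $\delta$, which equals one where $||\varpi|-\omega|\le M\delta$ and is supported in the \emph{band} $||\varpi|-\omega|\le2M\delta$. Define
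\[
G^\flat(\varpi)=(1-\chi)\,G(\rmi\varpi)+\chi\,\tilde G(\rmi\varpi),
\]
regarded as an operator on $L^2(-Y,Y)$. The symbol $G(1+\rmi\varpi)$ has a kernel in time of norm $\rmO(t^{-1/2}\rme^{-t})$. The $j$-th derivative of $G^\flat(\varpi)-G(1+\rmi\varpi)$ is $\rmO(\delta^{-1-j}(1+|\varpi|)^{-3/2})$. Hence the kernel of $G^\flat$ satisfies, for every $j$,
\begin{equation}\label{e:kernel}
\|G^\flat(t)\|\le C_j\delta^{-1}(1+|t|^{-1/2})(1+\delta|t|)^{-j}.
\end{equation}
We invert \eqref{e:v} in $L^2$ on the support of $1-\chi$, and in $\rme^{\xi/Y}L^2$ on the support of $\chi$. Lemma~\ref{l:ap} shows that $v$ has polynomial growth in both spaces. The initial value contributes through kernels that decay as in \eqref{e:kernel}. Thus $v=-G^\flat*F$ for $|\xi|\le Y$ and times larger than $T/4$, up to a negligible error. By \eqref{e:harm}, the same identity holds for the reference solution. Therefore
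\begin{equation}\label{e:rep}
w=-G^\flat*g+\text{negligible}.
\end{equation}
Together with \eqref{e:kernel}, this proves the second estimate.

\emph{Step 2: positivity up to one mode.} We claim that, for $\varpi\in\R$ and $h\in L^2(-Y,Y)$,
\begin{equation}\label{e:pos}
\Re\big\langle h,Z(\delta+\rmi\varpi)\big(G^\flat(\varpi)+1/K\big)h\big\rangle
\ge c\,\delta^\beta\|h\|^2-C\delta^{\beta-1/2}\,1_{\text{band}}(\varpi)\,|\hat h(\pm k_*)|^2,
\end{equation}
where $\pm$ is the sign of $\varpi$. With $\lambda=\rmi\varpi$, write
\[
G^\flat=G(\lambda+\delta)+(1-\chi)\big[G(\lambda)-G(\lambda+\delta)\big]+\chi\big[\tilde G(\lambda)-G(\lambda+\delta)\big].
\]
Lemma~\ref{l:freq} applies to the first term. On the support of $1-\chi$ we have $|\lambda-\lambda_0(k)|\ge cM\delta$. The symbol of the second term is thus at most $CM^{-1}|G(\lambda+\delta,k)|$ in modulus. Lemma~\ref{l:freq} absorbs it if $M$ is large, and we now fix $M$.

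For the third term, say near $\varpi=\omega$, Cauchy's estimate gives $\|\tilde G(\lambda)-\tilde G(\lambda+\delta)\|\le C\delta Y^4$. In \eqref{e:res} we have $p=\lambda+\delta-\rmi\omega$, which is comparable to $\delta$ in modulus. For $|\xi|\le Y$, the exponentials $\rme^{\pm\rmi k_+\xi}$ differ from $\rme^{\pm\rmi k_*\xi}$ by $\rmO(\delta^{1/2}Y)$. Hence
\[
\big|\big\langle h,\big(\tilde G(\lambda)-G(\lambda+\delta)\big)h\big\rangle\big|\le C\delta^{-1/2}|\hat h(k_*)|^2+C\delta^{1/2}Y^3\|h\|^2 .
\]
Finally, $|Z(\delta+\rmi\varpi)|$ is at least $c\delta^\beta$ everywhere, and at most $C\delta^\beta$ in the band. Since $\delta^{1/2}Y^3\to0$, this proves \eqref{e:pos}.

\emph{Step 3: the nonlinear inequality.} Since $2/\tau\le\delta$, Lemma~\ref{l:zf} applies with the weight $\varrho_t$. We integrate it over $|\xi|\le Y$ and insert \eqref{e:rep}. With $h=\varrho_tg$, this gives
\[
\int\big\langle h,\ \varrho_t\,Z_\delta(G^\flat*g+g/K)\big\rangle\,\rmd t'\le\text{negligible}.
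\]
The kernel of $Z_\delta(G^\flat+1/K)$ has first moment $\rmO(\delta^{-3})$, and it is negligible at lags larger than $\tau$. Commuting it with $\varrho_t$ therefore costs at most $C\delta^{-3}\tau^{-1}m(t)^2=C\delta^2m(t)^2$. We then apply Plancherel's theorem in time and \eqref{e:pos}. The symbol of the Gaussian in $\Pi$ is bounded below on the band, and $h$ is real. We obtain
\[
m(t)\le C\delta^{-1/4}\|\Pi h\|_{L^2(\R)}+\text{negligible}.
\]
Commuting $\Pi$ with $\varrho_t$ costs $CY^{1/2}(\delta\tau)^{-1}m(t)$, which is absorbed by the left-hand side.
\end{proof}

\section{The leading edge and the proof of selection}\label{s:5}

\subsection{An identity for the local amplitude}

The amplitude $\Pi F$ is determined by the requirement that $u$ does not grow exponentially in the wake. The identity below expresses this. It is an analogue of the relation used for the Fisher--KPP equation by Berestycki, Brunet and Derrida \cite{BBD}. Put
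\[
\phi(k)=\frac{\hat v(k,0)}{z(k)},\qquad c_D=\frac1{2\sqrt{\pi D}},
\]
and let $T^{1/2}\le L\le T^{1-\varepsilon}$.

\begin{Lemma}\label{l:id}
There are functions $Q(r,\xi)$ and $B_0(t)$ such that, for $|t-T|\le T/2$ and up to a negligible error,
\begin{equation}\label{e:id}
\Pi F(t)=B_0(t)+\int_0^{t+L}\!\!\int_{-Y}^YQ(t-t',\xi)\,\check F(\xi,t')\,\rmd\xi\,\rmd t' .
\end{equation}
For $|\xi|\le Y$ and $|r|\le2T$, they satisfy
\begin{itemize}
\item[(a)] $|Q(r,\xi)|\le CY\min(\delta^{3/2},|r|^{-3/2})$;
\item[(b)] $Q(r,\xi)=-c_D\,\xi\,r^{-3/2}+\rmO(Y^2T^{-2})$ if $r\ge T/4$;
\item[(c)] $B_0(t)=\rmi c_D\,\phi'(k_*)\,t^{-3/2}+\rmO(T^{-13/8})$;
\item[(d)] $\big|\int_{-L}^LQ(r,\xi)\rme^{-\rmi j\omega r}\,\rmd r\big|\le CYL^{-1/2}$ for all $j\in\Z$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $p$ be small with $\Re p>0$. By \eqref{e:kplus} and Lemma~\ref{l:ap}, $\hat v(k_+(p),t)$ is defined and grows at most polynomially in $t$. It solves \eqref{e:v} with $\lambda_0=\rmi\omega+p$. The coefficient of the growing exponential must vanish, that is,
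\[
\phi(k_+(p))=\int_0^\infty\!\!\int_\R\rme^{-pt'}\rme^{-\rmi(k_+(p)-k_*)\xi}\,\check F(\xi,t')\,\rmd\xi\,\rmd t' .
\]
We multiply by $\rme^{p^2/\delta^2+pt}/(2\pi\rmi)$ and integrate over the segment $\Re p=1/T$, $|\Im p|\le p_0$, where $p_0$ is small and fixed. With integrals over this segment, define
\begin{align*}
B_0(t)&=\frac1{2\pi\rmi}\int\rme^{p^2/\delta^2+pt}\,\phi(k_+(p))\,\rmd p,\\
Q(r,\xi)&=\frac1{2\pi\rmi}\int\rme^{p^2/\delta^2+pr}\big(1-\rme^{-\rmi(k_+(p)-k_*)\xi}\big)\,\rmd p .
\end{align*}
The term $1$ in $Q$ produces the Gaussian in the definition of $\Pi$, up to a negligible error. This gives \eqref{e:id}, with the integral taken over all $\xi$ and all $t'>0$. The region $|\xi|>Y$ is negligible, by Lemma~\ref{l:ap}, if $p_0$ is small. For $r<0$, shifting the contour to $\Re p=\delta$ gives
\[
|Q(r,\xi)|\le CY\rme^{-\delta|r|}+\rme^{-c/\delta^2}\rme^{-|r|/T},\qquad|\xi|\le Y .
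\]
So the region $t'>t+L$ is negligible as well.

For the estimates, we deform the contour to the rays $\arg p=\pm2\pi/3$ if $r\ge0$, and to $\arg p=\pm\pi/3$ if $r<0$. The connecting arcs near $|p|=p_0$ contribute $\rmO(\rme^{-c/\delta^2})$. On the rays,
\[
\big|\rme^{p^2/\delta^2+pr}\big|=\rme^{-|p|^2/(2\delta^2)-|p||r|/2},\qquad
\big|1-\rme^{-\rmi(k_+-k_*)\xi}\big|\le CY|p|^{1/2}\rme^{|p|^2/(4\delta^2)},
\]
where we used $Y\delta^{1/2}\le1$. This gives (a).

For (b), we expand
\[
1-\rme^{-\rmi(k_+-k_*)\xi}=\xi\sqrt{p/D}+\rmO(Y^2|p|)
\]
and use that $\sqrt p$ has the inverse Laplace transform $-r^{-3/2}/(2\sqrt\pi)$.

For (c), the bound $|v(\xi,0)|\le C(1+\xi)^{-9/4}$ for $\xi\ge0$ gives, for $k$ near $k_*$ with $\Im k\le0$,
\[
\phi(k)=\phi(k_*)+\phi'(k_*)(k-k_*)+\rmO(|k-k_*|^{5/4}).
\]
The constant term contributes negligibly. The linear term gives the leading order, and the remainder gives $\rmO(t^{-1-5/8})$.

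For (d), we first integrate in $r$. This produces the factor
\[
\frac{\rme^{(p-\rmi j\omega)L}-\rme^{-(p-\rmi j\omega)L}}{p-\rmi j\omega}.
\]
We deform to the left for the first term and to the right for the second. Each is bounded by $CY\int_0^\infty y^{-1/2}\rme^{-yL/2}\,\rmd y$.
\end{proof}

Define the \emph{mismatch} between the solution and the reference by
\begin{equation}\label{e:B}
B(t)=B_0(t)+\int_0^{t-L}\!\!\int_{-Y}^YQ(t-t',\xi)\,\check F(\xi,t')\,\rmd\xi\,\rmd t'-\alpha .
\end{equation}
It involves $F$ only at times that lie far in the past.

\begin{Proposition}\label{p:comb}
Up to a negligible error,
\[
\sup_{|\xi|\le Y/2}|w(\xi,T)|+m(T)\le C\,T^{5\varepsilon}\Big(\sup_{|t-T|\le2L\log T}|B(t)|+|\alpha|\,YL^{-1/2}\Big).
\]
\end{Proposition}

\begin{proof}
In \eqref{e:id}, we write $F=g+F_U$ for $|t-t'|\le L$. The temporal Fourier coefficients of $F_U$ satisfy $\sum_n\|F_n\|_{L^1}\le C|\alpha|$, by smoothness and decay. So (d) bounds the contribution of $F_U$, and
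\[
\Pi g(t)=B(t)+\rmO(|\alpha|YL^{-1/2})+\int_{-L}^L\!\int_{-Y}^YQ(r,\xi)\,\check g(\xi,t-r)\,\rmd\xi\,\rmd r+\text{negligible}.
\]
By (a), $\int_{-L}^L\|Q(r,\cdot)\|\,\rmd r\le CY^2\delta^{1/2}$. Let $S$ denote the bracket in the statement of the proposition. Proposition~\ref{p:rig} and Minkowski's inequality give, for $|t-T|\le L\log T$,
\[
m(t)\le C\delta^{-1/4}\tau^{1/2}S+CY^2\delta^{1/4}\sup_{|t'-t|\le L}m(t')+\text{negligible}.
\]
We iterate this inequality $\lfloor\log T\rfloor$ times. Since $m$ is polynomially bounded, the remainder is negligible, and $m(T)\le C\delta^{-3}S$. The bound for $w$ follows from the second estimate in Proposition~\ref{p:rig} and from \eqref{e:smooth}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:2}}

\emph{Step 1: decay of $F$.} Take $U=0$ and $L=T^{1-\varepsilon}$, and let $I(t)=\int_0^t\|F(t')\|_{L^2(\R)}\,\rmd t'$. By (a) and (c),
\[
|B|\le CT^{-3/2}+CY^2L^{-3/2}I(2T).
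\]
Proposition~\ref{p:comb} then gives
\begin{equation}\label{e:rec}
\int_{T-1}^{T}\|F(t')\|_{L^2(\R)}\,\rmd t'\le CT^{-3/2+7\varepsilon}\big(1+I(2T)\big).
\end{equation}
Summing over $T\in[t,2t]$, we find $I(2t)\le I(t)+Ct^{-1/3}(1+I(5t))$. By Lemma~\ref{l:ap}, $I$ grows at most polynomially. Each use of this inequality lowers the growth exponent by $1/3$, so after finitely many steps $I$ is bounded. Since $\varepsilon$ is arbitrary and $F$ is negligible for $|\xi|>Y$, \eqref{e:rec} yields
\begin{equation}\label{e:decay}
\int_{t}^{t+1}\!\!\int_\R(1+|\xi|)\,|F|\,\rmd\xi\,\rmd t'\le C_\gamma(1+t)^{-3/2+\gamma}\qquad\text{for every }\gamma>0 .
\end{equation}
This bound is uniform on bounded subsets of $\mathcal X$. We can therefore define
\begin{equation}\label{e:A}
\mathcal A(u_0)=c_D\Big(\rmi\phi'(k_*)-\int_0^\infty\!\!\int_\R\xi\,\check F(\xi,t)\,\rmd\xi\,\rmd t\Big).
\end{equation}
The first term is a bounded real-linear functional on $\mathcal X$. On bounded time intervals, $F$ depends continuously on $u_0$ in $L^2$, and it is uniformly localized in $\xi$. With \eqref{e:decay}, this shows that $\mathcal A$ is continuous.

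\emph{Step 2: convergence.} Take $\varepsilon=1/200$ and $L=T^{1/2}$. Let $U$ be the reference solution with amplitude
\[
\alpha=\mathcal A(u_0)\,T^{-3/2}.
\]
It is zero if $\mathcal A(u_0)=0$. Otherwise, by \eqref{e:shift}, it equals $U_*(\xi-\xi_0,\omega t+\vartheta_0)$ with
\[
\eta\xi_0=-\tfrac32\log T+\log\Big|\frac{\mathcal A(u_0)}{\alpha(U_*)}\Big|,\qquad
\vartheta_0=k_*\xi_0+\arg\frac{\mathcal A(u_0)}{\alpha(U_*)} .
\]
These formulas define $x_\infty$ and $\vartheta_\infty$ through $\sigma(T)=sT+\xi_0$ and $\vartheta(T)=\omega T+\vartheta_0$. If $U=0$, we put $\eta\xi_0=-\frac32\log T$.

Let $|t-T|\le2L\log T$, and split the integral in \eqref{e:B} at $t'=T^{1/2}$. By (a) and \eqref{e:decay}, the later times contribute $\rmO(T^{-7/4+\gamma})$ for every $\gamma>0$. By (b) and \eqref{e:decay}, the earlier times contribute
\[
-c_D\,T^{-3/2}\int_0^\infty\!\!\int_\R\xi\check F\,\rmd\xi\,\rmd t'+\rmO(T^{-7/4+\gamma}).
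\]
With (c) and \eqref{e:A}, the terms of order $T^{-3/2}$ cancel, and $B(t)=\rmO(T^{-13/8})$. Proposition~\ref{p:comb} gives
\[
|w(\xi,T)|\le CT^{-13/8+1/40}=CT^{-3/2-1/10},\qquad|\xi|\le Y/2 .
\]
Since $\rme^{-\eta\xi_0}$ is a constant multiple of $T^{3/2}$, it follows that
\[
|u-U|\le CT^{-1/10}\rme^{-\eta(\xi-\xi_0)}\qquad\text{for }t=T,\ |\xi|\le Y/2 .
\]
For $\xi\ge Y/2$, both $u$ and $U$ are negligible. For $\xi\le-Y/2$, the right-hand side of \eqref{e:main} exceeds the bound $|u-U|\le C\log T$ from Lemma~\ref{l:ap}. This proves (ii) and (iii).

\emph{Step 3: density.} Suppose that $\mathcal A(u_0)=0$. Choose $0\le\psi\in C_c^\infty(1,2)$, not identically zero, and put
\[
u_0^\ell(x)=u_0(x)+\ell^{-9/4}\rme^{-\eta x}\cos(k_*x)\,\psi(x/\ell).
\]
Then $\|u_0^\ell-u_0\|_{\mathcal X}\le C\max\psi$ for all $\ell\ge1$, and we may take $\max\psi$ as small as we like. As $\ell\to\infty$, the perturbation changes $\phi'(k_*)$ by $(c+\mathrm o(1))\,\ell^{-1/4}$, with $c\ne0$.

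It remains to bound the change of the integral in \eqref{e:A}. Gronwall's inequality gives
\[
\|\rme^{-\eta\xi/2}(v^\ell-v)(t)\|_{L^2}\le C\rme^{Ct-\eta\ell/2}.
\]
So, for a small $c'>0$, the region $t\le c'\ell$, $|\xi|\le\log^2\ell$ contributes an exponentially small amount. By Lemma~\ref{l:ap}, the region $t\le c'\ell$, $|\xi|\ge\log^2\ell$ contributes less than any power of $1/\ell$. By \eqref{e:decay}, the region $t\ge c'\ell$ contributes $\rmO(\ell^{-1/3})$. Hence $\mathcal A(u_0^\ell)\neq0$ for large $\ell$. The perturbation lies in $C_c^\infty$, so this proves (i).\qed

\section{Discussion}\label{s:6}

Under (H1) and (H2), Theorems~\ref{t:1} and~\ref{t:2} answer the selection question of \cite{S} for generic steep data. In particular, they show that coarsening cannot lock onto the primary front and change its wavenumber. The proof does not need to follow the coarsening process, because Lemma~\ref{l:zf} holds for perturbations of any size. Several questions remain.

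The most obvious one is the quartic potential. On $|u|\le1$ it corresponds to $K=3$, and Lemma~\ref{l:freq} is then false. Indeed $\Re G(0,1)=-0.386\ldots<-1/3$, while every multiplier made of time shifts is real at $\lambda=0$. To treat the quartic, one would have to use more about the front than its symmetry, for instance a bound on its amplitude.

Off-critical mixtures lack the symmetry $u\mapsto-u$, so half-period shifts are not available. Some restriction is to be expected there: in the simulations of \cite[\S7]{S}, the predicted wavenumber fails near the edge of the spinodal region.

For the exceptional data with $\mathcal A(u_0)=0$, we have shown only that the invasion lags behind the generic position. We have not determined their limit.

Finally, \eqref{e:main} guarantees a coherent zone of length proportional to $\log t$ behind the front. Simulations suggest that this zone grows linearly in time and ends at a coarsening front. A proof would require a nonlinear bound on the speed with which perturbations invade $u_{\mathrm p}$.

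\section{Appendix}

We prove Lemma~\ref{l:freq}. The main work is on the imaginary axis $\lambda=\rmi\varpi$. By conjugation symmetry, we may assume that $k\ge0$.

Let $\theta_0=\arctan0.7$. The phase $\theta=\arg Z(\rmi\varpi)$ is $2\omega$-periodic and equals $-\theta_0\varpi/\omega$ for $|\varpi|<\omega$. At the jumps we admit both one-sided values. In this appendix we write
\[
t=\tan\theta\in[-0.7,0.7],\qquad z=a+\rmi b,\qquad d=\Omega-\varpi,\qquad A=a-tb,\qquad B=b+ta .
\]
Thus $G=z/(R-\rmi d)$ and
\[
a=k^2-0.068573,\qquad b=0.523729\,k,\qquad \Omega=2.217632\,k-1.047458\,k^3,\qquad k_*^2=0.705719 ,
\]
rounded to six decimals. The real part of $\rme^{\rmi\theta}(G+1/K)$ has the sign of
\[
P=R(R+KA)+d(d-KB).
\]
We claim that $P>0$, except at the critical point $(\varpi,k)=(\omega,k_*)$.

\emph{Small and large $k$.} Minimizing over $d$ gives
\[
P\ge(R+KA/2)^2-K^2(1+t^2)|z|^2/4,\qquad |z|=k^2+\eta^2 .
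\]
This is positive if $R>0.166k^2+0.275k+0.115$. The condition holds at $k=0.4$, where it reads $0.297>0.252$, and at $k=1.25$, where it reads $0.734>0.719$. By monotonicity it holds for all $k\le0.4$, and, after division by $k^2$, for all $k\ge1.25$.

From now on, $0.4\le k\le1.25$. Then $a>0$ and $0.72<\Omega\le\omega$. Moreover $R+KA>0$: we have $A>0$ for $k\ge0.51$, while $R>0.19$ and $A>-0.06$ for $k\le0.51$.

\emph{Case 1: $\varpi\ge\Omega$.} Here $d\le0$. If $B\ge0$, the claim is clear. If $B<0$, then $t<0$, so $A\ge a$, and either $\varpi\le\omega$ or $\varpi\ge2\omega$. In the first case,
\[
|d|\le\omega-\Omega=\frac{4\eta(k+2k_*)}{(k+k_*)^2}\,R\le1.42R,\qquad |B|\le0.7a .
\]
So $|Bd|\le Ra$ and $P\ge R^2+d^2$. In the second case, $K|B|\le K(0.7a-b)<0.6<|d|$.

\emph{Case 2: $\varpi\le0$.} Write $\varpi=-\omega y$. Then $d=\Omega+\omega y$ and $t\le0.7\min(y,1)$. Put
\[
J_0=Kb-\Omega,\qquad J_1=K(b+0.7a)-\Omega-\omega=1.047458k^3+1.05k^2-1.432039k-1.313981 .
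\]
For $y\le1$ we have $KB-d\le\max(J_0,J_1)$, and for $y\ge1$ we have $KB-d\le J_1$. Both $J_0$ and $J_1$ are negative for $k\le1.14$, so $P>0$ there.

For $k\ge1.14$ we have $J_0<J_1$ and $\Omega+\omega\le2.22$. The function $d\,(d-K(b+0.7a))$ is increasing for $d\ge\Omega+\omega$. For all $y\ge0$ we therefore obtain
\[
P\ge R\big(R+K(a-0.7b)\big)-2.22\max(J_1,0).
\]
Both terms are nondecreasing in $k$. It suffices to compare the first at the left endpoint of each of four intervals with the second at the right endpoint:
\[
\begin{array}{l|cccc}
\text{interval}&[1.14,1.18]&[1.18,1.21]&[1.21,1.23]&[1.23,1.25]\\\hline
R(R+K(a-0.7b))\ \ge&0.55&0.85&1.15&1.39\\
2.22\,J_1\ \le&0.40&0.77&1.03&1.30
\end{array}
\]

\emph{Case 3: $0<\varpi<\Omega$.} Here $d>0$ and $t<0$, so $A\ge a$ and $B\le b$. Consequently
\[
P\ge R(R+Ka)-K^2b^2/4 .
\]
We have $K^2b^2/4\le0.1543k^2$ and
\[
R+Ka\ge k^4+0.0885k^2+0.3951\ge1.345k^2.
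\]
So $P>0$ if $R>0.115$. This covers $k\le0.6$ and $k\ge1.03$.

For $0.6\le k\le1.03$, we use that $t$ is concave on $0\le\varpi\le\omega$. Its tangent at $\varpi=\omega$ gives $t\le-0.7+0.733(\omega-\varpi)$. Hence
\[
KB\le E+1.1ad,\qquad E=K(b-0.7a)+1.1a(\omega-\Omega).
\]
At $k=k_*$ we have $b/a<0.691$, so $b-0.7a<0$. The derivative of $b-0.7a$ is $0.523729-1.4k$. Let $\epsilon=|k-k_*|$.

If $k_*\le k\le1.03$, then $E\le-0.97\epsilon+0.59\epsilon\le0$. The affine function $d\mapsto d-E-1.1ad$ is thus nonnegative at $d=0$. At $d=\Omega$, it is at least $\Omega-Kb-0.317a$. This expression is decreasing in $k$ and exceeds $0.01$ at $k=1.03$. So $d>KB$ and $P>0$.

If $0.6\le k<k_*$, then $E\le0.98\epsilon+0.45\epsilon$ and $0.291\le a\le0.638$. Therefore $a(1-1.1a)\ge0.19$ and
\[
P\ge KRa-\frac{(1.43\epsilon)^2}{4(1-1.1a)}\ge\Big(3.11a-\frac{0.52}{1-1.1a}\Big)\epsilon^2>0 .
\]
This proves the claim.

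\emph{Uniformity on the axis.} Near the critical point,
\[
\rmi\varpi-\lambda_0=\rmi(\varpi-\omega)+\big(D+\mathrm o(1)\big)(k-k_*)^2,
\]
and $|G|\to\infty$. Let $\theta_1=\arg z(k_*)$. Then $0<\theta_1<\theta_0<\pi/4$. Up to errors $\mathrm o(1)$, we find
\begin{align*}
\theta+\arg G&\in[\theta_1-\theta_0-\arg D,\ \theta_1-\theta_0+\pi/2]&&\text{for }\varpi<\omega,\\
\theta+\arg G&\in[\theta_1+\theta_0-\pi/2,\ \theta_1+\theta_0-\arg D]&&\text{for }\varpi>\omega .
\end{align*}
Both intervals are contained in $(-\pi/2,\pi/2)$. As $|\varpi|+|k|\to\infty$, we have $G\to0$. In the remaining compact region, $P>0$. It follows that, for some $c'>0$, all values of $Z\,(G+1/K-c')$ on the imaginary axis lie in the closed sector $|\arg|\le\pi/2-c'$.

\emph{The right half plane.} For $k\ne\pm k_*$, the function $\lambda\mapsto Z\,(G+1/K-c')$ is bounded and analytic in $\Re\lambda>0$, and continuous up to the boundary. By Poisson's formula, its values lie in the same convex sector. The case $k=\pm k_*$ follows by continuity. Since $\Re Z\ge|Z|\cos\theta_0$, we conclude that
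\[
\Re\big[Z(G+1/K)\big]\ge|Z|\big(|G+1/K-c'|\sin c'+c'\cos\theta_0\big)\ge c|Z|(1+|G|).
\]
This proves Lemma~\ref{l:freq}.\qed

\end{document}
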